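\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\sym}{\mathcal S}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\buex}{\overline{\mathbf{u}}}
\newcommand{\strain}{\boldsymbol{\varepsilon}}
\newcommand{\stress}{\boldsymbol{\sigma}}
\newcommand{\disc}{\mathcal{D}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Unbounded strains in non-linear elasticity]{Unbounded strains and an order barrier for Gradient Schemes in three-dimensional non-linear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

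\begin{abstract}
For a homogeneous elastic body with a smooth, uniformly convex stored energy, displacements are locally in $H^2$. We show that in dimension three this cannot be improved. For every $\beta<1/2$ we construct such an energy, depending on the linearised strain only, and an equilibrium whose strain and stress blow up like $|x|^{-\beta}$ at an interior point. The range of exponents is optimal. We deduce that, even for smooth laws and smooth loads, no Gradient Scheme chosen independently of the load can be guaranteed an algebraic order of convergence greater than one.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity and the approximation of solutions to
\begin{equation}\label{eq:strong}
\begin{array}{ll}
-\div DW(\strain(\buex))=\bF&\mbox{in }\Omega,\\
\buex=0&\mbox{on }\Gamma_D,\\
DW(\strain(\buex))\mathbf n=0&\mbox{on }\Gamma_N,
\end{array}
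\end{equation}
where $\Omega\subset\R^3$, $\strain(\buex)=(\nabla\buex+(\nabla\buex)^T)/2$, and the stored energy $W$ is smooth, uniformly convex and independent of $x$.

Droniou and Lamichhane \cite{DL} proved that Gradient Schemes, which include many conforming and non-conforming methods, converge for monotone stress-strain laws. Their theorem needs no regularity and, for non-linear laws, gives no rate. High-order error estimates such as those of \cite{BDS} assume that the solution is sufficiently smooth. Corners, interfaces and rough data are the familiar reasons for this assumption to fail. We ask whether the non-linearity alone can make it fail, and by how much.

The classical theory gives the following information (see \cite{Ne86,Mi} for the methods).
\begin{itemize}
\item Difference quotients and Korn's inequality give $\buex\in H^2_{\rm loc}$. In dimension three, it follows that $\strain(\buex)\in L^6_{\rm loc}$ and $\buex\in C^{0,1/2}_{\rm loc}$.
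\item In dimension two, solutions with smooth loads are smooth in the interior.
\end{itemize}
For the symmetric $p$-Laplacian, interior $C^{1,\theta}$ regularity holds in all dimensions if $p$ is close to $2$ \cite{ISSV}.

Singular minimisers are known for uniformly convex energies of the \emph{full} gradient. The first one is due to Ne\v{c}as \cite{Ne77}, in high dimension. \v{S}ver\'ak and Yan found Lipschitz \cite{SY1} and non-Lipschitz \cite{SY2} singular minimisers from $\R^3$ to $\R^5$, and Mooney and Savin \cite{MS} a Lipschitz one from $\R^3$ to $\R^2$. Recent examples concern Hessian energies in dimension five \cite{BS} and polyconvex energies of maps from $\R^2$ to $\R^6$ \cite{GT}. None of these solves \eqref{eq:strong}, and elasticity leaves less freedom. The displacement has three components, the stress must be symmetric, and it cannot depend on the local rotation. Moreover the method of \cite{SY1,SY2} rests on quadratic null Lagrangians, and no non-zero one depends on the strain only.

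The aim of this paper is to construct singular solutions to \eqref{eq:strong} with every blow-up exponent that the $H^2$ estimate allows. As in \cite{SY1,SY2,MS}, we choose the solution first and recover the energy by convex extension. The new part is the choice of the displacement and of the stress, which uses no null Lagrangian. A stiff double cone in axial compression is surrounded by a belt that spreads horizontally, and the two are joined through a thin layer of shear.

The paper is organised as follows. Section \ref{sec:main} states the results. Section \ref{sec:red} reduces them to one inequality between a stress field and a strain field. These fields are built in Section \ref{sec:ex}, and the last section records what remains open.

\section{Setting and main results}\label{sec:main}

Let $\sym$ be the space of symmetric $3\times3$ tensors, with the inner product ``$:$''. We assume that $\Omega$ is a bounded Lipschitz domain, that $\partial\Omega$ is the disjoint union of $\Gamma_D$ and $\Gamma_N$, and that $\Gamma_D$ has positive measure. The energy satisfies
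\begin{equation}\label{hyp:W}
\begin{array}{l}
W\in C^\infty(\sym),\quad DW(0)=0,\quad\mbox{and there are $\sigma_*,\sigma^*>0$ such that}\\
\sigma_*|\zeta|^2\le D^2W(\xi)\zeta:\zeta\le\sigma^*|\zeta|^2\quad\mbox{for all }\xi,\zeta\in\sym.
\end{array}
\end{equation}
The law $DW$ then satisfies all the assumptions made in \cite{DL} on non-linear laws. For $\bF\in L^2(\Omega)^3$, Problem \eqref{eq:strong} has a unique weak solution, which minimises the total energy.

\begin{theorem}[Singular equilibria]\label{th:sing}
Let $0<\beta<1/2$. There exist an energy $W$ satisfying \eqref{hyp:W} and a displacement $\bu\in C^\infty(\R^3\setminus\{0\})^3$, positively homogeneous of degree $1-\beta$, such that $\div DW(\strain(\bu))=0$ weakly in the unit ball and
\[
c|x|^{-\beta}\le|\strain(\bu)(x)|\le C|x|^{-\beta}\quad\mbox{for some }c,C>0.
\]
The energy is transversely isotropic and $\bu$ is axisymmetric.
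\end{theorem}

\begin{remark}
No such solution exists for $\beta\ge1/2$, since it would not belong to $H^2_{\rm loc}$.
\end{remark}

A Gradient Discretisation $\disc$ in the sense of \cite{DL} comes with a finite dimensional space $\mathbf X_\disc$ of unknowns and a linear discrete gradient $\nabla_\disc:\mathbf X_\disc\to L^2(\Omega)^{3\times3}$. The next theorem uses nothing else about $\disc$.

\begin{theorem}[Optimal regularity and order barrier]\label{th:barrier}
Let $\beta$ and $W$ be as in Theorem \ref{th:sing}. There exist a cube $K\subset\Omega$ and loads $(\bF_y)_{y\in K}$, all translates of one function in $C_c^\infty(\Omega)^3$, whose solutions $\buex_y$ to \eqref{eq:strong} have the following properties.
\begin{enumerate}
\item Near the point $y$, we have $\buex_y\notin W^{2,3/(1+\beta)}$, $\strain(\buex_y)\notin L^{3/\beta}$, and $\buex_y\notin C^{0,\theta}$ for $\theta>1-\beta$.
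\item There is $c>0$ such that every Gradient Discretisation with $N\ge1$ unknowns satisfies
\begin{equation}\label{eq:barrier}
\sup_{y\in K}\ \min_{\bv\in\mathbf X_\disc}\|\nabla\buex_y-\nabla_\disc\bv\|_{L^2(\Omega)}\ge c\,N^{-\frac12+\frac\beta3}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Letting $\beta\to1/2$ shows that the spaces $H^2$, $L^6$ and $C^{0,1/2}$ of the introduction are optimal in the class \eqref{hyp:W}. On quasi-uniform meshes of size $h$, the right-hand side of \eqref{eq:barrier} is of order $h^{3/2-\beta}$, whatever the polynomial degree. By C\'ea's lemma, conforming linear elements achieve $O(h)$ for every $H^2$ solution. Order one is therefore the best algebraic order valid for the whole class. The theorem does not apply to meshes adapted to the load.
\end{remark}

\section{Reduction to convex pairs}\label{sec:red}

From now on $\beta\in(0,1/2)$ is fixed and $\alpha=1-\beta$. We write $d(x,y)$ for the angle between the lines $\R x$ and $\R y$.

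\begin{definition}[Convex pair]
A \emph{pair} consists of an odd displacement $\bu$ and an even, symmetric, divergence-free stress $\stress$ on $\R^3\setminus\{0\}$, positively homogeneous of degrees $\alpha$ and $-\beta$, such that $E:=\frac12\stress:\strain>0$, where $\strain=\strain(\bu)$. Its \emph{gap} is
\[
\Lambda(x,y)=2\sqrt{E(x)E(y)}-\stress(x):\strain(y).
\]
The pair is \emph{convex} if, for some $c>0$, $\Lambda(x,y)\ge c\,d(x,y)^2$ for all unit vectors $x,y$.
\end{definition}

The gap is even and homogeneous in each variable, so convexity can be tested on any convenient representatives of the lines. The following result is proved in Section \ref{sec:ex}.

\begin{proposition}\label{prop:pair}
There exists a smooth convex pair that is equivariant under all orthogonal maps preserving the $x_3$ axis.
\end{proposition}

\subsection{The stored energy}

The next argument is a homogeneous version of known convex extensions \cite{Gh,SY1,SY2,MS}. We apply it to the complementary energy.

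\medskip
\begin{proof}[Proof of Theorem \ref{th:sing}]
Take the pair given by Proposition \ref{prop:pair}.

\textbf{Step 1}: The set of stresses.

For unit vectors $x,y$ and $a,b\ge0$,
\[
a^2E(x)+b^2E(y)-ab\,\stress(x):\strain(y)
=\big(a\sqrt{E(x)}-b\sqrt{E(y)}\big)^2+ab\,\Lambda(x,y).
\]
Since $\stress/\sqrt E$ is Lipschitz continuous for the distance $d$, the right-hand side is at least $c|a\stress(x)-b\stress(y)|^2$. By homogeneity,
\begin{equation}\label{eq:tangent}
E(x)-E(y)-\strain(y):(\stress(x)-\stress(y))\ge c|\stress(x)-\stress(y)|^2
\end{equation}
for all $x,y\ne0$. This remains true if one of the triples $(E,\strain,\stress)$ is replaced by zero.

Adding the first identity to the one with the two points exchanged shows that, on compact sets, $(\stress(x)-\stress(y)):(\strain(x)-\strain(y))\ge c\min|x\pm y|^2$. Hence $\stress$ is an injective immersion of $(\R^3\setminus\{0\})/\pm$. It is proper into $\sym\setminus\{0\}$, so its image $M$ is a smooth closed conical submanifold of $\sym\setminus\{0\}$. We regard $E$ and $\strain$ as functions on $M$.

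\textbf{Step 2}: Local extension.

Let $N_\delta=\{\xi:\operatorname{dist}(\xi,M)\le\delta|\xi|\}$. For small $\delta$, the nearest point projection $\pi$ onto $M$ is smooth on $N_\delta\setminus\{0\}$. Set
\[
\Phi(\xi)=E(\pi\xi)+\strain(\pi\xi):(\xi-\pi\xi)+L|\xi-\pi\xi|^2,\qquad\Phi(0)=0.
\]
By \eqref{eq:tangent}, $D\Phi=\strain$ on $M$, and the tangential block of $D^2\Phi$ on $M$ is at least $2c$. The normal block is $2L$ and the mixed block does not depend on $L$. For large $L$, therefore, $D^2\Phi\ge c$ on some $N_{\delta_0}\setminus\{0\}$.

We claim that, for small $\delta$ and some $c'>0$,
\begin{equation}\label{eq:tangent2}
\Phi(\xi)\ge\Phi(\zeta)+D\Phi(\zeta):(\xi-\zeta)+2c'|\xi-\zeta|^2\quad\mbox{for }\xi,\zeta\in N_\delta.
\end{equation}
Normalise so that $|\xi|^2+|\zeta|^2=1$. If $|\xi-\zeta|$ is below a threshold depending only on $\delta_0$, the segment $[\xi,\zeta]$ lies in $N_{\delta_0}\setminus\{0\}$ and Taylor's formula applies. Otherwise \eqref{eq:tangent2} follows from \eqref{eq:tangent} and the continuity of $\Phi$ and $D\Phi$.

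\textbf{Step 3}: Global extension.

Define
\[
\Psi(\xi)=\sup_{\zeta\in N_\delta}\big[\Phi(\zeta)+D\Phi(\zeta):(\xi-\zeta)+c'|\xi-\zeta|^2\big].
\]
This is finite, by \eqref{eq:tangent2} written with $\xi=0$. It is homogeneous of degree two, it equals $\Phi$ on $N_\delta$, and $\Psi-c'|\cdot|^2$ is convex.

Average $\Psi$ over rotations of the Euclidean space $\sym$, using smooth probability densities that concentrate at the identity. The averages $\Psi_i$ have the same homogeneity and convexity and are smooth away from $0$. They converge to $\Psi$ in $C^2$ on the unit vectors of $N_{\delta/2}$. Let $\chi$ be a smooth cut-off, homogeneous of degree zero, equal to $1$ on $N_{\delta/4}$ and supported in $N_{\delta/2}$. For large $i$, the function $W^*=\chi\Psi+(1-\chi)\Psi_i$ is uniformly convex, homogeneous of degree two and smooth away from $0$, and $DW^*(\stress(x))=\strain(x)$. These properties survive averaging over the symmetry group of the pair.

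The Legendre transform $W_0$ of $W^*$ is again uniformly convex, homogeneous of degree two and smooth away from $0$, and $DW_0(\strain(x))=\stress(x)$.

\textbf{Step 4}: Smoothing at zero strain.

Choose $\nu>0$ with $W_0\ge2\nu|\cdot|^2$ and set $W_1=1+\nu|\cdot|^2$. Let $m$ be smooth and convex, with $m(r)=|r|/2$ for $|r|\ge1/2$. Then $W=\frac12(W_0+W_1)+m(W_0-W_1)$ equals $W_1$ near $0$ and $W_0$ outside a bounded set. Its Hessian dominates a convex combination of those of $W_0$ and $W_1$, so \eqref{hyp:W} holds.

After multiplying the pair by a large constant, we have $DW(\strain(\bu))=\stress$ in the punctured unit ball. The flux of $\stress$ through a sphere of radius $r$ is $O(r^{2-\beta})$, so $\div\stress=0$ holds weakly across the origin. Finally, $E>0$ implies that $\strain$ does not vanish.
\end{proof}

\subsection{The order barrier}

\begin{proof}[Proof of Theorem \ref{th:barrier}]
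Let $\chi$ be a smooth cut-off with small support, equal to $1$ near $0$. Choose the cube $K$ so that $\buex_y=(\chi\bu)(\cdot-y)$ has compact support in $\Omega$ for all $y\in K$. The load $\bF_y=-\div DW(\strain(\buex_y))$ vanishes near $y$ and outside this support, and it is smooth elsewhere. Thus $\buex_y$ solves \eqref{eq:strong}, and (1) follows from homogeneity.

For (2) we use the classical averaging argument for Kolmogorov widths, see \cite{Pi}. Let $e$ be the left-hand side of \eqref{eq:barrier} and let $g=\nabla(\chi\bu)$. Embed $\Omega$ in a large flat torus, extend functions by zero, and cover the torus by $N_0$ translates of $K$. The corresponding translates of $\nabla_\disc\mathbf X_\disc$ span a space of dimension at most $N_0N$, which lies within distance $e$ of every translate of $g$. Let $P$ be the orthogonal projection onto its complexification, and let $g=\sum_kg_k$ be the Fourier expansion of $g$. Averaging over all translations gives
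\[
e^2\ge\sum_{g_k\ne0}(1-p_k)\|g_k\|^2,\qquad p_k=\frac{\|Pg_k\|^2}{\|g_k\|^2}\in[0,1],\qquad\sum_kp_k\le N_0N.
\]
The Fourier transform of $\nabla\bu$ is homogeneous of degree $\beta-3$, smooth away from $0$ and not identically zero there. The cut-off changes it at infinity by a rapidly decreasing function. Hence $\|g_k\|\ge c|k|^{\beta-3}$ for all large $k$ in an open cone. At least $2N_0N$ of these frequencies satisfy $|k|\le CN^{1/3}$, and so $e^2\ge cN^{1+(2\beta-6)/3}$. This is \eqref{eq:barrier}.
\end{proof}

\section{Construction of a convex pair}\label{sec:ex}

\subsection{Axisymmetric fields}

We use cylindrical coordinates $(\rho,\varphi,z)$. Fields are defined for $z\ge0$ and extended by reflection. Their non-zero components are written
\[
\stress=[A,H,T,Q]=[\sigma_{\rho\rho},\sigma_{\varphi\varphi},\sigma_{\rho z},\sigma_{zz}],\qquad
\strain=[e_1,e_2,\gamma,q]=[\varepsilon_{\rho\rho},\varepsilon_{\varphi\varphi},2\varepsilon_{\rho z},\varepsilon_{zz}].
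\]
If the azimuths of $x$ and $y$ differ by $\varphi$, then
\begin{equation}\label{eq:rot}
\begin{aligned}
\stress(x):\strain(y)={}&Ae_1+He_2+T\gamma+Qq\\
&-T\gamma(1-\cos\varphi)-(A-H)(e_1-e_2)\sin^2\varphi,
\end{aligned}
\end{equation}
where the stress components are taken at $x$ and the strain components at $y$.

Away from the axis, we evaluate the fields at $\rho=1$ as functions of $t=z/\rho$. For $\bu=\rho^\alpha(U(t)\be_\rho+V(t)\be_z)$,
\[
\strain=[\alpha U-tU',\ U,\ U'+\alpha V-tV',\ V'].
\]
In terms of the tractions $X=T-tA$ and $Y=Q-tT$, the equation $\div\stress=0$ reads
\begin{equation}\label{eq:equil}
X'=H-(1+\alpha)A,\qquad Y'=-(1+\alpha)T.
\end{equation}
We shall always impose the \emph{work identity} $E'=\stress':\strain$, or equivalently $E'=\stress:\strain'$. By \eqref{eq:equil}, the energy and the work identity take the form
\begin{equation}\label{eq:work}
\begin{aligned}
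2E&=XU'+YV'+(\alpha A+H)U+\alpha TV,\\
E'&=(H-\alpha A)U'+(\alpha A+H)'U+\alpha(T'V-TV').
\end{aligned}
\end{equation}
Setting $G=E-(\alpha A+H)U-\alpha TV$ turns this into
\begin{equation}\label{eq:ode}
YV'=2G-XU'+(\alpha A+H)U+\alpha TV,\qquad G'=-2\alpha(AU'+TV').
\end{equation}
Given $U$ and $\stress$ with $Y\ne0$, this is a linear system for $(V,G)$ that contains no derivative of the stress.

The relation $dE=\strain:d\stress$ holds in the radial direction by homogeneity, and in the azimuthal direction by symmetry. The work identity therefore implies that $\Lambda$ and its first derivatives vanish where $d(x,y)=0$.

\subsection{A pair with a discontinuous stress}

Set
\[
\omega=1-2\beta,\qquad b=4/\beta,\qquad\tau=b-2,\qquad
r_\beta=1-\frac{12\beta^2}{\alpha(33-38\beta)}.
\]
We have
\begin{equation}\label{eq:margin}
\sqrt{r_\beta}>1-\beta/2>3/4,\qquad\mbox{so that}\qquad\vartheta:=\frac2\beta\big(1-\sqrt{r_\beta}\big)\in(0,1).
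\end{equation}
Indeed, the first inequality amounts to $48\beta<(1-\beta)(4-\beta)(33-38\beta)$. The left-hand side increases with $\beta$, the right-hand side decreases, and at $\beta=1/2$ they equal $24$ and $49/2$.

Let $w$ be the convex profile given by Lemma \ref{lem:profile} below for this $\vartheta$. Put
\[
w_0=w(0),\qquad k_*=\frac{12w_0}{33-38\beta},\qquad f_1=\frac{4\alpha w_0}{\beta},\qquad f_0=f_1-4\beta k_*=r_\beta f_1.
\]
We use parameters $0<\eta\ll\kappa\ll1$ and $k\in[k_*/2,2k_*]$. Until the end of Section \ref{sec:gap}, the constants $c$, $C$ and those in $O(\cdot)$ do not depend on these parameters, unless stated otherwise.

\subsubsection{The stress}
In the \emph{cap} $\{\rho\le z\}$, we evaluate the fields at $z=1$ as functions of $s=\rho/z$, and set
\[
\stress^c=-\big[p+(1-\kappa)s^2,\ p+(\omega-3\kappa)s^2,\ 2s,\ b\big],\qquad p=1+\kappa+(11-8\beta)k\eta.
\]
In the \emph{belt} $\{0\le z\le\rho\}$, we set
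\[
\stress^b=[0,0,0,-\tau]-k\eta\big[11,\ 11-3\beta,\ 8\beta t,\ 4\beta^2(t^2-1)+8\beta\big].
\]
Direct differentiation shows that both fields are divergence-free. On the cone $s=t=1$ they have the same tractions $X=(11-8\beta)k\eta$ and $Y=-\tau$. Their jump there is
\[
J=\stress^b-\stress^c=[j,j_H,j,j],\qquad j=2+O(\eta),\qquad j_H=2\alpha+O(\kappa).
\]

\subsubsection{The displacement in the cap}
For $\bu=z^\alpha(R(s)\be_\rho+Z(s)\be_z)$, we have
\[
\strain=[R',\ R/s,\ \alpha R-sR'+Z',\ \alpha Z-sZ'].
\]
The definition of $E$ and the work identity become
\begin{equation}\label{eq:capode}
\begin{aligned}
\tau sZ'&=2E+b\alpha Z+\big(p-(1+\kappa)s^2\big)R'+\big(p/s+(\omega-3\kappa+2\alpha)s\big)R,\\
E'&=2\kappa sR'-2(\omega-3\kappa+\alpha)R-2Z'.
\end{aligned}
\end{equation}
We add two solutions of this linear system. The first, with energy $E_0$, is
\[
R_0=\kappa\eta s,\qquad Z_0=-\eta(a+a_2s^2),\qquad a_2=\frac{\kappa(2\alpha-4\kappa)}{b(1+\beta)}>0,
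\]
where $a$ is a free constant. The second has
\[
R_1=\eta\,w(n),\qquad n=(s-1)/\eta,
\]
and $(Z_1,E_1)$ is the solution of \eqref{eq:capode} that vanishes for $s\le1-2\eta$. Below, $w$ and its derivatives are evaluated at $n$.

On $[1-2\eta,1]$ we have $p-(1+\kappa)s^2=O(\eta)$ and $w\le2w'$. Since $w'$ is non-decreasing, Gronwall's lemma gives $|Z_1|+|E_1|\le C\kappa\eta w'$. Returning to \eqref{eq:capode}, differentiating it, and using $w'\le Cw''$, we obtain
\[
Z_1'=O(\eta w'),\quad Z_1''=O(w''),\quad E_1'=2\kappa sw'+O(\eta w'),\quad E_1''=2\kappa sw''/\eta+O(w'').
\]
As $\eta\ll\kappa$, it follows that
\begin{equation}\label{eq:E1}
0\le E_1\le C\kappa\eta,\qquad0\le E_1'\le3\kappa w',\qquad E_1''\ge\kappa w''/\eta.
\end{equation}

Now let $(R,Z,E)$ be the sum of the two solutions. We have
\[
J:\strain(s)=j\big(\alpha(R+Z)+(1-s)(R'+Z')\big)+j_HR/s.
\]
We choose $a$ so that
\begin{equation}\label{eq:orth}
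J:\strain(1)=(\alpha j+j_H)R(1)+\alpha jZ(1)=0.
\end{equation}
This gives $a=2w_0+O(\kappa)$, and hence $E=\eta f_1+O(\kappa\eta)$ throughout the cap.

Let $\mu=\min(1,|n|)$, so that $1-s\le\mu$ and $1-w'\le C\mu$. The estimates above yield, for $0\le s\le1$,
\begin{equation}\label{eq:capest}
\begin{gathered}
\strain(s)=w'\strain(1)+O(\eta\mu),\qquad E(s)=E(1)+O(\kappa\eta\mu),\\
-J:\strain(s)=2\eta\big(2\alpha(w_0-w)+nw'\big)+O(\kappa\eta\mu).
\end{gathered}
\end{equation}

\subsubsection{The displacement in the belt}
Let $U$ be the even quadratic polynomial that continues the horizontal displacement of the cap in a $C^1$ way, that is, $U(1)=R(1)$ and $U'(1)=\alpha R(1)-R'(1)$. Then
\[
U=U^0+O(\eta),\qquad U^0=(1-t^2)/2.
\]
Continue $(V,G)$ from $t=1$ to $[0,1]$ by solving \eqref{eq:ode}. By \eqref{eq:orth}, the quantity $(\alpha A+H)U+\alpha TV$ has no jump at $t=1$. Hence $V'$, $\strain$ and $E$ are continuous across the cone.

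In the belt, $V$ and $G$ are $O(\eta)$ together with their derivatives, and $H-\alpha A=-8\beta k\eta$. From \eqref{eq:work} we get
\[
E=E(1)-4\beta k\eta(1-t^2)+O(\eta^2),\qquad
\tau V'=XU'+(\alpha A+H)U-2E+O(\eta^2).
\]
Integration by parts and \eqref{eq:equil} give
\[
\int_0^1\big(XU'+(\alpha A+H)U\big)\,dt=-\tfrac{11}3(1+2\alpha)k\eta+O(\eta^2).
\]
Since $V(1)=-2\eta w_0+O(\kappa\eta)$ and $2\tau w_0-2f_1=4w_0$, we find
\[
\tau V(0)=\eta\Big(\frac{33-38\beta}3\,k-4w_0+O(\kappa)\Big).
\]
By the intermediate value theorem, we can fix $k=k_*+O(\kappa)$ such that $V(0)=0$. By uniqueness in \eqref{eq:ode}, $V$ then extends as a smooth odd function, so the reflected fields are smooth across $z=0$. In the belt we have, in $C^2$ norm,
\begin{equation}\label{eq:beltest}
\begin{gathered}
E=\eta(f_0+4\beta k_*t^2)+O(\kappa\eta),\\
\strain=\strain^0+O(\eta),\qquad\strain^0=[t^2+\alpha U^0,\ U^0,\ -t,\ 0].
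\end{gathered}
\end{equation}
In particular $E>0$ everywhere.

\subsection{Convexity}\label{sec:gap}

\begin{proposition}\label{prop:gap}
If $\kappa$ is small enough, and $\eta$ is small enough in terms of $\kappa$, then $\Lambda(x,y)\ge c_0\,d(x,y)^2$ for some $c_0=c_0(\kappa,\eta)>0$. On the cone, $\stress(x)$ may be given either of its one-sided values.
\end{proposition}

\begin{proof}
Points of the cap are taken on $z=1$ and points of the belt on $\rho=1$. We denote by $y_1$ the point $\rho=z=1$ with the same azimuth as $y$.

\textbf{Step 1}: Both points in the cap.

Identify $x,y$ with points of the unit disc and set $h=x-y$. We have $\Lambda=D-(\sqrt{E(x)}-\sqrt{E(y)})^2$, where
\[
D=E(x)-E(y)-\strain(y):(\stress(x)-\stress(y))
\]
is linear in the displacement. On the disc, $\stress^c$ is a polynomial of degree two. The work identity therefore gives
\[
D=E(x)-E(y)-\nabla E(y)\cdot h+\strain(y):\big((\omega-3\kappa)|h|^2\mathbf I_2+(2\beta+2\kappa)h\otimes h\big),
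\]
where $\mathbf I_2$ is the horizontal identity. Write $D=D_0+D_1$ according to the two parts of the displacement.

For the first part, the horizontal strain is constant and $E_0$ is quadratic. Thus $D_0$ is a quadratic form in $h$, and it equals its symmetrisation, which is half the product of the increments of stress and strain. Since $Q$ is constant, only the shear components contribute, and
\[
D_0=\eta(\beta\kappa+2a_2)|h|^2\ge\beta\kappa\eta|h|^2.
\]

For the second part, the horizontal strain is positive semi-definite and $\omega>3\kappa$, so the last term of $D_1$ is non-negative. By \eqref{eq:E1} and $(w')^2\le Cw''$, the radial function $E_1$ satisfies $\nabla^2E_1\ge\frac c{\kappa\eta}\nabla E_1\otimes\nabla E_1$. Lemma \ref{lem:exp} then gives
\[
D_1\ge\frac c{\kappa\eta}\big(E_1(x)-E_1(y)\big)^2.
\]
Finally, $E\ge c\eta$ and $|\nabla E_0|\le C\kappa\eta$, so
\[
\big(\sqrt{E(x)}-\sqrt{E(y)}\big)^2\le C\kappa^2\eta|h|^2+\frac C\eta\big(E_1(x)-E_1(y)\big)^2.
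\]
For small $\kappa$ we conclude that $\Lambda\ge\frac12\beta\kappa\eta|h|^2$.

\textbf{Step 2}: Both points in the belt.

Here we allow $t_x,t_y\in[-1,1]$. Define $P_x=(\sqrt{f_0},\,2\sqrt{\beta k_*}\,t_x\be_\rho(x))\in\R\times\R^2$, so that $f_0\le|P_x|^2\le f_1$. Write
\[
\stress(x):\strain(y)=2E(y)+(\stress(x)-\stress(y)):\strain(y)
\]
and note that $\stress(x)-\stress(y)=O(\eta)$. From \eqref{eq:rot} and \eqref{eq:beltest} we obtain $\Lambda/\eta=\Lambda_0+O(\kappa)$ in $C^2$ norm, where
\[
\Lambda_0=2\big(|P_x||P_y|-P_x\cdot P_y\big)-3\beta k_*\big(t_y^2-\beta U^0(t_y)\big)\sin^2\varphi.
\]
Both $\Lambda$ and $\Lambda_0$ vanish with their first derivatives where $d=0$. The error is therefore $O(\kappa d^2)$.

The distance from $P_y$ to the line $\R P_x$ is at least $2\sqrt{\beta k_*}\,|t_y\sin\varphi|$. Hence
\[
2\big(|P_x||P_y|-P_x\cdot P_y\big)\ge\frac{|P_x\times P_y|^2}{|P_x||P_y|}\ge4\sqrt{r_\beta}\,\beta k_*t_y^2\sin^2\varphi.
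\]
Since $4\sqrt{r_\beta}>3$ by \eqref{eq:margin}, it follows that
\[
\Lambda_0\ge c\big(|t_x\be_\rho(x)-t_y\be_\rho(y)|^2+\sin^2\varphi\big)\ge c\,d^2.
\]
Thus $\Lambda\ge c\eta d^2$ for small $\kappa$.

\textbf{Step 3}: $x$ in the cap and $y$ in the belt.

Write $s=s_x$ and $t=t_y$, both in $[0,1]$. Up to an error $O(\kappa)$, which also bounds its $t$ derivative, $-\stress(x):\strain(y)$ equals
\begin{align*}
\Xi(s,t,\varphi)={}&(1-st\cos\varphi)^2+\omega s^2t^2\sin^2\varphi\\
&+U^0(t)\Big(s^2\big((\alpha+\omega)\cos^2\varphi+(1+\alpha\omega)\sin^2\varphi\big)-\beta\Big).
\end{align*}
We have $\alpha+\omega\ge\beta$, $1+\alpha\omega\ge\beta$ and $(1-s^2)(1-t^2)\le(1-st)^2$. Hence
\[
\Xi\ge(1-st\cos\varphi)^2-\tfrac\beta2(1-s^2)(1-t^2)\ge\tfrac34(1-st\cos\varphi)^2.
\]
Moreover $\partial_t\Xi(1,1,0)=-2\omega<0$. Fix a neighbourhood of $(1,1,0)$, depending only on $\beta$, in which $\partial_t\Xi\le-\omega$.

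Outside this neighbourhood, $\Lambda\ge c-C\kappa>0$. Inside it,
\[
\Lambda(x,y)=\Lambda(x,y_1)+\stress(x):(\strain(y_1)-\strain(y))+O(\eta(1-t))\ge\Lambda(x,y_1)+\tfrac\omega2(1-t),
\]
and Step 1 applies to $\Lambda(x,y_1)$.

\textbf{Step 4}: $x$ in the belt and $y$ in the cap.

Let $E_*=E(y_1)$, and let $n$, $\mu$ and $w$ refer to the point $y$. Since $\stress(x)-\stress^b(y_1)=O(\eta)$, the estimates \eqref{eq:capest} give
\[
(\stress(x)-\stress^b(y_1)):\strain(y)=w'\big(\stress(x):\strain(y_1)-2E_*\big)+O(\eta^2\mu).
\]
By Step 1, $\stress^b(y_1):\strain(y)\le2\sqrt{E_*E(y)}+J:\strain(y)$. Adding these relations, we obtain
\begin{align*}
\Lambda(x,y)\ge{}&w'\Lambda(x,y_1)-J:\strain(y)-C\eta^2\mu\\
&+2\big(\sqrt{E(x)}-\sqrt{E_*}\big)\big(\sqrt{E(y)}-w'\sqrt{E_*}\big).
\end{align*}
By \eqref{eq:capest} and \eqref{eq:beltest}, the last term is at least
\[
-2\eta f_1\big(1-\sqrt{r_\beta}\big)(1-w')-C\kappa\eta\mu=-4\alpha\vartheta w_0\eta(1-w')-C\kappa\eta\mu.
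\]
The last line of \eqref{eq:capest} and Lemma \ref{lem:profile} now yield
\begin{align*}
\Lambda(x,y)&\ge w'\Lambda(x,y_1)+2\eta\big(2\alpha(w_0-w)+nw'-2\alpha\vartheta w_0(1-w')\big)-C\kappa\eta\mu\\
&\ge w'\Lambda(x,y_1)+c\eta\mu.
\end{align*}
Since $1-w'\le C\mu$ and $d(y,y_1)\le C\mu$, Step 2 completes the proof.
\end{proof}

\subsection{Smoothing the jump}

We now fix $\kappa$ and $\eta$, and allow constants to depend on them. Near the cone we use the variable $t$ on both sides. There,
\[
J:\strain(t)=j\big(\alpha(U+V)+(1-t)(U'+V')\big)+j_HU.
\]
The second derivatives of $U$ and $V$ drop out of the derivative at $t=1$. Since $U'(1)=-1+O(\eta)$ and $V'(1)=O(\eta)$, on both sides of the cone we have
\begin{equation}\label{eq:sign}
J:\strain'(1)=-\beta j(U'+V')+j_HU'=-2\omega+O(\kappa)<0.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
\textbf{Step 1}: The smooth pair.

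Near $t=1$, and with smooth functions $g_i$, we can write
\[
X=X^b+(t-1)_+g_1,\qquad Y=Y^b+(t-1)_+g_2,\qquad U=U^b+(t-1)_+^2g_3,
\]
where the superscript $b$ denotes the belt formulae. Let $\Theta$ be smooth, with $\Theta(r)=r_+$ for $|r|\ge1$ and $\Theta''>0$ on $(-1,1)$. For small $\ell>0$, replace $(t-1)_+$ by $\ell\Theta(r)$, where $r=(t-1)/\ell$. This defines $X_\ell$, $Y_\ell$ and $U_\ell$, and then a smooth divergence-free stress $\stress_\ell$ through \eqref{eq:equil}. These fields are unchanged outside $I=[1-\ell,1+\ell]$, and on $I$
\begin{equation}\label{eq:mix}
\stress_\ell=\stress^b(1)-\Theta'(r)J+O(\ell).
\end{equation}

The displacement $z^\alpha\be_z$ satisfies the work identity in the cap. Let $(V_\ell,G_\ell)$ be the solution of \eqref{eq:ode}, with data $\stress_\ell$ and $U_\ell$, for which $V_\ell=V+\lambda t^\alpha$ when $t>1+\ell$. The coefficients of \eqref{eq:ode} have changed by $O(\ell)$ in $L^1$. Hence
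\[
V_\ell(0)=\lambda\big(V^h(0)+O(\ell)\big)+O(\ell),
\]
where $V^h$ solves the unsmoothed system with $U=0$ and equals $t^\alpha$ for $t>1$. For this solution $G^h(1)=-\alpha(b-4)/2$, so that
\[
V^h(0)=1-\alpha\frac{b-4}{b-2}+O(\eta)>0,
\]
provided $\eta$ was chosen small enough. We can thus take $\lambda=O(\ell)$ such that $V_\ell(0)=0$. The resulting fields are smooth on $\R^3\setminus\{0\}$ and have the required symmetries.

Outside $I$, the new fields differ from the old ones by $O(\ell)$ in $C^2$. On $I$, \eqref{eq:orth} and \eqref{eq:mix} show that $(\alpha A+H)U+\alpha TV$ has changed by $O(\ell)$, and that its new derivative is bounded independently of $\ell$. From \eqref{eq:ode} we deduce:
\begin{itemize}
\item $\strain_\ell=\strain+O(\ell)$ and $E_\ell=E+O(\ell)$, so that $E_\ell>0$;
\item $\strain_\ell'$, $E_\ell'$ and $\stress_\ell'+\ell^{-1}\Theta''(r)J$ are bounded on $I$ independently of $\ell$, and they tend to the one-sided derivatives of the old fields at $t=1^\pm$ as $\ell\to0$ and $r\to\pm1$.
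\end{itemize}

\textbf{Step 2}: Nearby points close to the cone.

Let $\widehat\stress=\stress_\ell/\sqrt{2E_\ell}$ and $\widehat\strain=\strain_\ell/\sqrt{2E_\ell}$. The new gap, divided by $2\sqrt{E_\ell(x)E_\ell(y)}$, is $\widehat\Lambda=1-\widehat\stress(x):\widehat\strain(y)$. The work identity gives $\widehat\stress':\widehat\strain=0$. For $\varphi=0$ it follows that
\[
\widehat\Lambda=\int_{t_y}^{t_x}\int_{t_y}^{t}\mathcal K(t,t')\,dt'\,dt,\qquad\mathcal K(t,t')=\widehat\stress'(t):\widehat\strain'(t').
\]
By Proposition \ref{prop:gap}, the kernel of the old pair is positive at $(1^+,1^+)$ and at $(1^-,1^-)$. The computation of \eqref{eq:sign}, the bound on $\strain_\ell'$ and \eqref{eq:orth} give $-J:\widehat\strain'(t')\ge c$ for $t'$ near $1$, uniformly in $\ell$.

Fix $r_1\in(1/2,1)$ close to $1$ and let $I'=[1-r_1\ell,1+r_1\ell]$. On $I'$ we have $\Theta''\ge c$. By Step 1, for all sufficiently small $r_0$ and $\ell$, and for $t,t'\in[1-r_0,1+r_0]$,
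\[
\mathcal K\ge c\ \mbox{ if $t,t'$ lie on the same side of $I'$},\qquad
\mathcal K\ge c/\ell\ \mbox{ if }t\in I',\qquad\mathcal K\ge-C.
\]
Here $c$ and $C$ do not depend on $r_0$ or $\ell$.

Travelling from $t_y$ to $t_x$, let $l_1,l_2,l_3\ge0$ be the lengths covered before, inside and after $I'$. If $I'$ is not met, the whole length is $l_1$. Then
\[
\widehat\Lambda\ge\frac c2(l_1^2+l_3^2)+\frac c\ell\,l_2\Big(l_1+\frac{l_2}2\Big)-Cl_3(l_1+l_2).
\]
If $l_1l_3>0$ then $l_2\ge\ell$, so $Cl_1l_3$ is absorbed by $cl_1l_2/\ell$ when $r_0$ is small. The term $Cl_2l_3$ is absorbed by Young's inequality when $\ell$ is small. Thus $\widehat\Lambda\ge c(t_x-t_y)^2$ for $\varphi=0$.

By \eqref{eq:rot}, a non-zero $\varphi$ adds to the gap the quantity
\[
(1-\cos\varphi)\big(T\gamma+(1+\cos\varphi)(A-H)(e_1-e_2)\big).
\]
By Proposition \ref{prop:gap}, the second factor is positive at $t_x=t_y=1$, $\varphi=0$ for both one-sided stresses. It is then positive for their convex combinations, and so for $\stress_\ell$ by \eqref{eq:mix}. After decreasing and fixing $r_0$, we obtain $\widehat\Lambda\ge cd^2$ whenever $|t_x-1|$, $|t_y-1|$ and $|\varphi|$ are at most $r_0$.

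\textbf{Step 3}: All other points.

There is $r_2>0$ such that any two remaining points with $d<r_2$ lie on the same side of the cone, at a fixed distance from it. There, the two gaps differ by $O(\ell)$ in $C^2$ and both vanish to second order where $d=0$. They therefore differ by $O(\ell d^2)$.

If $d\ge r_2$, we use that $\stress_\ell(x)$ is within $O(\ell)$ of $\stress(x)$, or of a convex combination of the one-sided values at a point of the cone at distance $O(\ell)$. The gap is then at least $cr_2^2-O(\ell)$. In both cases Proposition \ref{prop:gap} gives the required bound for small $\ell$.
\end{proof}

\subsection{Technical lemmas}

\begin{lemma}\label{lem:profile}
Let $\alpha\in(1/2,1)$ and $\vartheta\in(0,1)$. There exist $w\in C^\infty(\R)$ and $c,C>0$ such that $w=0$ on $(-\infty,-2]$, $w'(0)=1$ and, for all $n\le0$, $0\le w'(n)\le Cw''(n)$ and
\begin{equation}\label{eq:profile}
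2\alpha\big(w(0)-w(n)\big)+nw'(n)-2\alpha\vartheta w(0)\big(1-w'(n)\big)\ge c\min(1,|n|).
\end{equation}
\end{lemma}

\begin{proof}
For small $\delta>0$, take $w=0$ on $(-\infty,-1-\delta]$ and $w'(n)=1+\delta n$ for $n\ge-1$. In between, choose $w'$ smooth with $w''>0$, and equal to $\exp(-1/(n+1+\delta))$ near the left endpoint. Then $w'\le Cw''$ on $(-\infty,0]$ and $|w(0)-1|\le\delta$.

For $-1\le n\le0$, convexity gives $w(0)-w(n)\ge|n|w'(n)$. The left-hand side of \eqref{eq:profile} is then at least $(2\alpha-1-O(\delta))|n|$. For $n\le-1$, it is at least
\[
2\alpha(1-\vartheta)(1-w'(n))+(2\alpha-1)w'(n)-O(\delta).
\]
Since $0\le w'(n)\le1$, both bounds give \eqref{eq:profile} for small $\delta$.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $f$ be of class $C^2$ on a convex set, with $\nabla^2f\ge L\nabla f\otimes\nabla f$ and $L|f|\le C_0$ for some $L>0$. Then
\[
f(x)-f(y)-\nabla f(y)\cdot(x-y)\ge c(C_0)\,L\,\big(f(x)-f(y)\big)^2.
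\]
\end{lemma}

\begin{proof}
The function $e^{-Lf}$ is concave. With $r=L(f(x)-f(y))$, its tangent inequality at $y$ shows that the left-hand side is at least $(e^{-r}-1+r)/L$. This is at least $c(C_0)r^2/L$ because $|r|\le2C_0$.
\end{proof}

\section{Conclusion}

A three-dimensional elastic body can develop unbounded strain and stress at an interior point, although the material is homogeneous, the energy is smooth and uniformly convex, and the load is smooth. Every blow-up exponent compatible with the $H^2$ estimate occurs. The smoothness assumed in high-order error estimates therefore cannot be deduced from the data, and order one is the best algebraic rate that a Gradient Scheme chosen in advance can guarantee for this class of laws.

The energies built here are transversely isotropic, and we give no bound on their ratio $\sigma^*/\sigma_*$. The construction does not settle the isotropic case. In particular, it does not decide whether solutions to the three-dimensional Hencky--von Mises model are everywhere regular.

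\end{document}
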